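\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\cX}{\mathscr X}
\newcommand{\di}{\partial_\infty}
\newcommand{\bT}{\partial_{\rm T}}
\newcommand{\dT}{d_{\rm T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sm}{\setminus}
\newcommand{\asrk}{\operatorname{asrk}}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\im}{\operatorname{im}}

\begin{document}

\title{Rank rigidity without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a geodesically complete $\CAT(0)$ space of bounded geometry and
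asymptotic rank $n\ge2$. We show that if every geodesic line lies in a flat
$n$-dimensional half-space, then $X$ is a symmetric space, a Euclidean
building, or a product. No isometries of $X$ are required. For $n=2$ this
proves the diameter rigidity conjecture of Ballmann and Buyalo for spaces of
bounded geometry, and shows that the group in its statement is superfluous.
The proof exploits the hyperbolic behavior of $X$ in dimension $n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
By the rank rigidity theorem of Ballmann~\cite{Bal} and
Burns--Spatzier~\cite{BurS}, an irreducible Hadamard manifold of higher rank
with a quotient of finite volume is a symmetric space. The quotient can be
traded for the duality condition~\cite{EbeH} or for homogeneity~\cite{Heb}.
Ballmann and Buyalo~\cite{BalBu} conjectured a singular version: a proper,
geodesically complete $\CAT(0)$ space whose Tits boundary has diameter $\pi$,
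and which has a group of isometries with full limit set, should be a symmetric
space, a Euclidean building, or a product. For geometric group actions this
has been confirmed for polyhedra of low dimension~\cite{BalB1,BalB3}, for cube
complexes~\cite{CapS}, and for spaces without $3$-flats~\cite{Sta3}.
See~\cite{OntR,Ric,Sta1,Sta2} for further results. All of these depend on
isometries, which provide recurrent geodesics, axes, or periodic flats.

We prove a rigidity theorem in which isometries play no role. Our guide is the
principle, established by Kleiner and Lang~\cite{KleLa}, that a space of
asymptotic rank $n$ behaves hyperbolically in dimension $n$. In particular,
its $n$-flats satisfy a Morse Lemma, and transversally to an $(n-1)$-flat the
space resembles a tree. If there are sufficiently many flat pieces of
dimension $n$, these two facts force a finite reflection group on every flat.

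\subsection{Setup}
A proper metric space $X$ has \emph{bounded geometry} if for all
$r,\epsilon>0$ there is an $N$ such that every $r$-ball can be covered by $N$
balls of radius $\epsilon$. Examples are proper spaces with cocompact isometry
group and Hadamard manifolds with Ricci curvature bounded below.

As in Section~4 of~\cite{KleLa}, an \emph{asymptotic subset} of $X$ is a
compact Gromov--Hausdorff limit of subsets of $X$ rescaled by factors tending
to zero. The \emph{asymptotic rank} $\asrk(X)$ is the supremum of the
dimensions of normed spaces whose unit balls are asymptotic subsets. For a
proper and cocompact $\CAT(0)$ space it is the maximal dimension of a
flat~\cite{Kle}. Euclidean buildings are understood in the sense
of~\cite{KleLe}.

\subsection{Main results}

\begin{theorem}[rank rigidity]\label{thm:main}
Let $X$ be a geodesically complete $\CAT(0)$ space of bounded geometry with
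$2\le\asrk(X)=n<\infty$. Then the following are equivalent:
\begin{enumerate}
\item every geodesic line lies in a flat $n$-dimensional half-space;
\item every geodesic line lies in an $n$-flat;
\item $X$ is a product of one or more factors, each of which is a symmetric
space of non-compact type, a Euclidean building, or Gromov hyperbolic.
\end{enumerate}
\end{theorem}

The closest earlier result is Theorem~A in Stadler's paper~\cite{Sta1}. It
derives rigidity from~(2) for proper spaces with $(n-1)$-dimensional Tits
boundary, provided that there is a periodic $n$-flat.
Theorem~\ref{thm:main} needs no periodic flat, nor any other symmetry, and
half-spaces suffice. In return, our compactness and rank assumptions are
uniform over $X$. (For cocompact spaces they agree with Stadler's.)
Theorem~\ref{thm:main} may also be compared with a theorem of Kleiner, proved
in~\cite{BalsL}: a proper $n$-dimensional $\CAT(0)$ space in which any two
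points lie in an $n$-flat is a Euclidean building. Here the dimension is
restricted only at large scales, so that symmetric spaces are included.

A line whose endpoints are at Tits distance $\pi$ bounds a flat half-plane
(Proposition~II.9.21 in~\cite{BriH}). Thus the case $n=2$ reads as follows.

\begin{corollary}[diameter rigidity]\label{cor:diam}
Let $X$ be a geodesically complete $\CAT(0)$ space of bounded geometry and
asymptotic rank two. If the Tits boundary of $X$ has diameter $\pi$, then $X$
is a symmetric space of rank two, a two-dimensional Euclidean building, or a
product of two Gromov hyperbolic spaces.
\end{corollary}

For spaces with a geometric group action this is due to Stadler~\cite{Sta3},
following work of Ricks~\cite{Ric}. Corollary~\ref{cor:diam} gives the
Ballmann--Buyalo conjecture in asymptotic rank two for all spaces of bounded
geometry, whatever the group.

We do not prove the conjecture in general. In fact, without a group the
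dimension $n$ in Theorem~\ref{thm:main} cannot be lowered. For $n\ge3$, attach
$n$ half-spaces to $\R^n$ along $n$ generic hyperplanes through the origin. A
line enters at most two of them and therefore lies in an $(n-1)$-flat. This
space is the cone over a hemispherex of Ballmann and Brin~\cite{BalB2,BalB3}
and is neither a product nor a building.

\subsection{Walls and regular points}
A point of the Tits boundary $\bT X$ is \emph{regular} if it has a
neighborhood contained in a round $(n-1)$-sphere. As in~\cite{BalsL,Sta1},
rigidity will follow from theorems of Lytchak and Leeb once a single regular
point has been found. We find it in three steps.

First we show that a ray asymptotic to a line eventually comes uniformly close
to the parallel set of the line (Proposition~\ref{prop:parallel}).
Consequently, if a flat branches along half of a hyperplane, then it branches
along the entire hyperplane. We call such hyperplanes \emph{walls}.

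Next we deduce that the mirror image of a wall in a transverse wall is again a
wall. By bounded geometry, transverse walls then meet at a definite angle
(Proposition~\ref{prop:angles}).

The remaining difficulty is that branching in $\bT X$ need not produce any
wall. Two flats may separate along a convex hypersurface that drifts away
sublinearly from every hyperplane. In~\cite{Sta1,Sta3} isometries are used to
bring the separation back into a compact set. We work with the convex
hypersurfaces themselves. If there is no regular point, an integral geometric
argument produces arbitrarily many of them that cross pairwise and have almost
constant normals near the crossings (Proposition~\ref{prop:regular}). In
suitable limits of $X$ they become walls, in violation of the angle bound.

\section{Preliminaries}

Until Section~\ref{sect:rigidity} we assume that $X$ is as in
Theorem~\ref{thm:main} and satisfies~(1).

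\subsection{Metric notions}
We refer to~\cite{BriH} for the geometry of $\CAT(0)$ spaces. Balls $B(x,r)$
and neighborhoods $N_r(A)$ are closed, and lines and rays have unit speed. The
distance between asymptotic rays is non-increasing.

A \emph{flat} is an $n$-flat unless another dimension is specified, and a
\emph{half-flat} is a flat $n$-dimensional half-space. A line in a half-flat
lies in the boundary of a smaller half-flat. A \emph{chart} is an isometric
embedding $\Phi$ of $\R^n$. For a unit vector $e$ we write $\Phi(\infty e)$
for the endpoint of the ray $t\mapsto\Phi(te)$.

The union of all flats parallel to a $k$-flat $E$ is the \emph{parallel set}
$P(E)$. It is closed and convex, and splits as $\R^k\times Y$ with a
\emph{cross section} $Y$. If $E$ lies within bounded distance of a closed
convex set $A$, then this distance is a constant $s$, and the nearest point
projection $\pi$ to $A$ maps $E$ isometrically onto a parallel flat.
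Furthermore, $d(x,\pi(y))^2=d(x,y)^2+s^2$ for $x,y\in E$.

\subsection{Limits}\label{subsect:limits}
Let $\cX$ be the class of all pointed Gromov--Hausdorff limits of sequences
$(X,x_k)$. By bounded geometry, every sequence of pointed members of $\cX$
subconverges to a member of $\cX$. We pass to subsequences without further
notice, and arrange at the same time that finitely many given sequences of
lines, charts, or $1$-Lipschitz maps converge.

All members of $\cX$ are geodesically complete $\CAT(0)$ spaces with uniformly
bounded geometry. They also satisfy~(1), because a line in a limit is a limit
of segments, and segments extend to lines. \emph{In
Sections~\ref{sect:morse}--\ref{sect:walls} the ambient space may be any
member of $\cX$. We still denote it by $X$. The constants depend only on
$\cX$.}

For $\zeta\in\di X$ and $x\in X$, let $\rho_x$ be the ray from $x$ to $\zeta$,
and put
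\[
d_\zeta(x,y):=\lim_{t\to\infty}d(\rho_x(t),\rho_y(t)).
\]
Let the base points run out along one of these rays. Then the maps
$x\mapsto\rho_x(t)$ subconverge to a map $f_\zeta$ from $X$ into a member of
$\cX$ with
\[
d(f_\zeta(x),f_\zeta(y))=d_\zeta(x,y).
\]
If $c$ is a line with endpoint $\zeta$, then $f_\zeta$ is isometric on $P(c)$.
Any two such lines are mapped to parallel lines. This construction is a
variant of Leeb's space of strong asymptote classes~\cite{Lee} and of the
pulling operation in~\cite{GurS}.

\subsection{Tits boundary}\label{subsect:tits}
By Theorem~A in~\cite{Kle}, a $\CAT(0)$ space of geometric dimension at least
$k$ has subsets that converge, after rescaling, to the unit ball of $\R^k$.
Compact subsets of the Tits cone of $X$ are asymptotic subsets (Lemma~9.1
in~\cite{KleLa}). Hence the $\CAT(1)$ space $(\bT X,\dT)$ has dimension at
most $n-1$.

Two points at distance at least $\pi$ are \emph{antipodes}. We will use the
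following known results in the last section.

\begin{enumerate}
\item[(T1)] In a $\CAT(1)$ space of dimension $n-1$, a geodesic that ends on a
round $(n-1)$-sphere can be prolonged in this sphere as a local geodesic
(\cite{BalsL}; see also Section~2.3 in~\cite{Sta1}).
\item[(T2)] If $\eta,\xi$ are antipodes in the Tits boundary of a proper,
geodesically complete $\CAT(0)$ space, then there are lines from $\eta$ to
points $\xi_k$ that converge to $\xi$ in the cone topology (Lemma~3.3
in~\cite{Sta1}).
\item[(T3)] A finite-dimensional, geodesically complete $\CAT(1)$ space is a
spherical join or a spherical building if it has a non-empty, proper closed
subset that contains all antipodes of its points (Lytchak~\cite{Lyt}, Main
Theorem).
\item[(T4)] A proper, geodesically complete $\CAT(0)$ space whose Tits
boundary is a connected, thick, irreducible spherical building is a symmetric
space or a Euclidean building (Leeb~\cite{Lee}, Main Theorem). If the Tits
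boundary is a join, then the space is a product (Proposition~2.3.7
in~\cite{KleLe}).
\end{enumerate}

\section{Hyperbolicity in dimension $n$}\label{sect:morse}

We record the two forms of higher rank hyperbolicity that we need. The first
is a local version, for flats, of the Morse Lemmas in Section~5
of~\cite{KleLa}. In this special case there is a short direct proof.

\begin{lemma}[Morse Lemma]\label{lem:morse}
There is a constant $D$ such that any two parallel flats are at distance less
than $D$. Furthermore, for every $K>0$ there is an $R(K)>0$ with the following
property. If $F,G$ are flats, $x\in F$, and $F\cap B(x,R(K))\subset N_K(G)$,
then every point of $(F\cup G)\cap B(x,K)$ is within distance $D$ of both $F$
and $G$.
\end{lemma}

\begin{proof}
Parallel flats at distance $s$ span a copy of $\R^n\times[0,s]$. If $s$ could
be arbitrarily large, then the unit ball of $\R^{n+1}$ would be an asymptotic
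subset of the original space. This gives $D$.

If the second assertion failed for some $K$ and all radii, then in a limit we
would find flats $F\subset N_K(G)$ and a point on one of them at distance at
least $D$ from the other. But such flats are parallel.
\end{proof}

\begin{lemma}[cross sections]\label{lem:cross}
The cross sections of parallel sets of $(n-1)$-flats are uniformly Gromov
hyperbolic.
\end{lemma}

\begin{proof}
Otherwise some ultralimit $Y_\omega$ of such cross sections, rescaled by
factors tending to zero, is not an $\R$-tree. Then $\R^{n-1}\times Y_\omega$
has geometric dimension at least $n+1$. Its compact subsets are asymptotic
subsets of the original space, and so are the limits of their rescalings. By
the theorem of Kleiner quoted in Section~\ref{subsect:tits}, this contradicts
the rank assumption.
\end{proof}

Let $Y$ be such a cross section, and let $y_-,y_+,y_0\in\di Y$ be distinct.
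Any two of these points are joined by a line. There is a unique choice of
Busemann functions $\beta_-,\beta_+,\beta_0$ for them such that the sum of any
two vanishes on the lines joining the respective points. We call these
functions \emph{normalized}. The following statements hold in trees with
$C_0=0$. By tree approximation they hold in $Y$ with a uniform constant $C_0$.
\begin{enumerate}
\item[(H1)] Let $r,r'$ be asymptotic rays such that $r(0)$ is the point of $r$
nearest to $r'(0)$, at distance $s$. Then $d(r'(s),r(0))\le C_0$.
\item[(H2)] Let $\ell,\ell_1$ be lines from $y_-$ to $y_+,y_0$, respectively,
both parametrized by the normalized function $\beta_-$. Then
$d(\ell(t),\ell_1(t))\le C_0$ for $t\le0$, and
$d(\ell_1(t),\im(\ell))\ge t-C_0$ for $t\ge0$.
\end{enumerate}

\section{Parallel sets}\label{sect:parallel}

In a symmetric space or a Euclidean building, a ray asymptotic to a line is
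strongly asymptotic to its parallel set. We now prove this for $X$, up to a
uniform error.

\begin{proposition}[approaching parallel sets]\label{prop:parallel}
There is a constant $D_1$ such that
$f_\zeta(X)\subset N_{D_1}(f_\zeta(P(c)))$ for every line $c$ with
$c(\infty)=\zeta$.
\end{proposition}

\begin{proof}
Put $P:=P(c)$ and $f:=f_\zeta$. Let $x\in X$, $\rho:=\rho_x$, and
$w:=d(f(x),f(P))$. Replacing $c$ by a parallel line, we assume that $f(c(0))$
is the point of $f(P)$ nearest to $f(x)$. Then $d(\rho(t),c(t))\to w$, and
$d(\rho(t),P)\ge w$ for all $t\ge0$.

For $T>0$, extend the ray from $\rho(T)$ to $c(-\infty)$ to a line $\sigma_T$
with $\sigma_T(T)=\rho(T)$ and $\sigma_T(-\infty)=c(-\infty)$. The function
$d(\sigma_T(t),c(t))$ is non-decreasing in $t$. Hence, along some sequence
$T\to\infty$, the lines $\sigma_T$ converge to a line $c'$ in $P$ for which
$s:=d(c'(t),c(t))$ is constant.

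\emph{We claim that $c'=c$.} Put $w':=d_\zeta(x,c'(0))$. By the choice of $c$,
$w'^2\ge w^2+s^2$. Let $\tau\in(0,1)$ and $m_T:=\sigma_T(\tau T)$. Then
\begin{equation}\label{eq:between}
d(m_T,c'(\tau T))\le\tau w'+o(1),\qquad
d(m_T,\rho(\tau T))\le(1-\tau)w'+o(1).
\end{equation}
The first inequality follows from convexity on $[0,T]$. For the second, use
convexity on $[t_0,T]$, and note that
$d(\sigma_T(t_0),\rho(t_0))\to d(c'(t_0),\rho(t_0))$, which is close to $w'$
for large $t_0$.

Thus $m_T$ is at distance $o(1)$ from the point dividing the segment from
$c'(\tau T)$ to $\rho(\tau T)$ in the ratio $\tau:1-\tau$. By monotonicity,
$d(m_T,c(\tau T))\ge s-o(1)$. The $\CAT(0)$ inequality now gives
\[
s^2\le(1-\tau)s^2+\tau w^2-\tau(1-\tau)w'^2\le(1-\tau)^2s^2+\tau^2w^2.
\]
As $\tau$ can be arbitrarily small, $s=0$. This proves the claim. In
particular $w'=w$, and~\eqref{eq:between} shows that
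\begin{equation}\label{eq:height}
d(m_T,P)\ge\tau w-o(1).
\end{equation}

Fix orthonormal vectors $e,\nu\in\R^n$, and put $H:=\{p:\la p,\nu\ra\ge0\}$.
By~(1) there are isometric embeddings $\Psi_T\colon H\to X$ with
$\Psi_T(te)=\sigma_T(t)$. They subconverge to an embedding $\Psi$ with
$\Psi(te)=c(t)$, whose image lies in $P$. Let $p\in H$. The distance between
$\Psi_T(p+te)$ and $\Psi(p+te)$ is $o(1)$ for $t=0$ and at most $w+2|p|+o(1)$
for $t=T$. Hence
\[
d(\Psi_T(p+\tau Te),\Psi(p+\tau Te))\le\tau(w+2|p|)+o(1).
\]
The distance between $\Psi_T(p+te)$ and $c(t)$ is non-decreasing in $t$, so
\[
d(\Psi_T(p+\tau Te),c(\tau T))\ge|p|-o(1).
\]

Suppose now that arbitrarily large values of $w$ occur in $\cX$. Put
$K:=C_0+1$ and $\tau:=K/w$. With base points $c(\tau T)$, let first
$T\to\infty$ and then $w\to\infty$. By~\eqref{eq:height} and the last two
estimates, we obtain isometric embeddings $\Psi',\Psi''$ of $H$ into a member
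of $\cX$ such that $d(\Psi''(0),\im(\Psi'))\ge K$ and, for all $p\in H$,
\[
d(\Psi''(p),\Psi'(p))\le K,\qquad d(\Psi''(p),\Psi'(0))\ge|p|.
\]
Both half-flats lie in the parallel set of $\Psi'(\partial H)$. They project
to asymptotic rays $r',r''$ in the cross section. The point of $r'$ nearest to
$r''(0)$ is $r'(0)$, at distance $K$, and $d(r''(K),r'(0))\ge K$. This
contradicts~(H1).
\end{proof}

Two charts $\Phi,\Psi$ are \emph{matched in direction $e$} if there is an
$s\ge0$ such that
\[
\lim_{t\to\infty}d(\Phi(p+te),\Psi(q+te))^2=|p-q|^2+s^2
\quad\text{for all }p,q\in\R^n.
\]
Then $\zeta:=\Phi(\infty e)=\Psi(\infty e)$, and $f_\zeta$ maps the two flats
to parallel flats at distance $s<D$. The definition still makes sense if
$\Phi$ is only defined on a half-space into whose interior $e$ points.

\begin{corollary}[matching]\label{cor:match}
Let $\Phi$ be a chart, or an isometric embedding of a half-space into whose
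interior $e$ points. Let $c$ be a line with endpoint $\zeta=\Phi(\infty e)$.
Then some chart with image in $P(c)$ is matched with $\Phi$ in direction $e$.
\end{corollary}

\begin{proof}
By geodesic completeness, for every $p\in\R^n$ there is an $x_p\in X$ with
$\rho_{x_p}(t)=\Phi(p+te)$ for large $t$. The map $p\mapsto f_\zeta(x_p)$ is a
chart, and its lines in direction $e$ are parallel to $f_\zeta\circ c$. By
Proposition~\ref{prop:parallel}, its image is within distance $D_1$ of
$f_\zeta(P(c))$. Project it to this closed convex set, and pull the result
back to $P(c)$.
\end{proof}

Let $\Phi$ be a chart with image $F$. We identify unit vectors $\eta$ with the
points $\Phi(\infty\eta)$ and put $P_\eta:=P(\Phi(\R\eta))$. We call $\eta$
\emph{generic} if $P_\eta\subset N_D(F)$.

\begin{lemma}[generic directions]\label{lem:generic}
Almost every $\eta$ is generic. If $\eta$ is generic, $G$ is a flat with
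$\eta\in\di G$, and $p\in\R^n$, then $d(\Phi(p+t\eta),G)<D$ for all large $t$.
\end{lemma}

\begin{proof}
The function $d(z,P_\eta)$ is lower semicontinuous in $\eta$ and
$1$-Lipschitz in $z$. As $X$ is separable, almost every $\eta$ is a point of
approximate continuity for all $z$ simultaneously. Fix such an $\eta$ and a
point $z\in P_\eta$, and put $h:=d(z,F)$. Write $P_\eta=\R\times Y$ and
$F=\R\times A$. For a unit vector $a\perp\eta$, let $r_a$ be the ray in $Y$
from the projection of $z$ to $a\in\di A$.

Given $a$, approximate continuity provides unit vectors
$u_k=\cos(\alpha_k)\eta+\sin(\alpha_k)a_k$, with $a_k\perp\eta$, such that
$0<\alpha_k\to0$, $a_k\to a$, and $d(z,P_{u_k})\to0$. Lines parallel to
$\Phi(\R u_k)$ have constant distance from $F$. Hence the ray from $z$ to
$u_k$ stays at distance at least $h-2d(z,P_{u_k})$ from $F$. This ray projects
onto $r_{a_k}$. It follows that $r_a$ has constant distance $h$ from $A$.

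Thus every ray from $z$ to $\di F$ has constant distance $h$ from $F$, and so
projects isometrically to $F$. Together these rays define a $1$-Lipschitz map
$\R^n\to X$ whose composition with the projection to $F$ is an isometry. This
map is a chart parallel to $F$, hence $h<D$.

If $\eta$ is generic, then Proposition~\ref{prop:parallel} gives
\begin{equation}\label{eq:generic}
f_\eta(X)\subset N_{D_1+D}(f_\eta(F)).
\end{equation}
So the flats $f_\eta(G)$ and $f_\eta(F)$ are parallel, at distance less than
$D$. This yields the second assertion.
\end{proof}

\begin{proposition}[flats near rays]\label{prop:flats}
Put $D_2:=D_1+2D$. For all $x\in X$ and $\zeta\in\di X$ there is a flat $G$
with $\zeta\in\di G$ and $d(x,G)\le D_2$. Every line lies in the
$D_2$-neighborhood of a flat.
\end{proposition}

\begin{proof}
Let $Z$ be the set of all $\zeta$ for which the first assertion holds for
every $x$. Since $X$ is proper, $Z$ is closed in the cone topology.

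Suppose that $\eta$ is generic for some chart, and let $c$ be a line through
$x$ with endpoint $\eta$. Corollary~\ref{cor:match} (matching) provides a flat
$G\subset P(c)$, and $d(x,G)=d_\eta(x,G)\le D_2$ by~\eqref{eq:generic}. Thus
$\eta\in Z$. By Lemma~\ref{lem:generic}, $Z$ contains the boundary of every
flat.

By Corollary~\ref{cor:match} again, every interior point of the hemisphere at
infinity of a half-flat lies in the boundary of a flat. In view of~(1), it
follows that $Z=\di X$. For the last assertion, apply the first one to $c(-k)$
and $c(\infty)$, and let $k\to\infty$.
\end{proof}

\section{Walls}\label{sect:walls}

Let $\Phi$ be a chart, $\nu$ a unit vector, and $V:=\nu^\perp$. Write
$P(\Phi(V))=V\times Y$ and $\Phi(v+t\nu)=(v,\ell(t))$, where $\ell$ is a line
in $Y$ from $y_-$ to $y_+$.

\begin{definition}[wall]\label{def:wall}
For every $y_0\in\di Y\sm\{y_-,y_+\}$, with normalized Busemann functions
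$\beta_-,\beta_+,\beta_0$, the hyperplane
\[
\{p\in\R^n:\beta_-(\ell(\la p,\nu\ra))=0\}
\]
is called a \emph{wall} of $\Phi$ with normal $\nu$.
\end{definition}

Replacing $\nu$ by $-\nu$ gives the same walls. Note that a wall has an exact
position, although the branching it describes is only coarsely localized. This
will prevent errors from accumulating under repeated reflections.

\begin{lemma}[detecting walls]\label{lem:detect}
Let $G$ be a flat and $K>D$. Suppose that $d(\Phi(p),G)\le K$ whenever
$\la p,\nu\ra\le0$, with equality for $p=0$. Then $\Phi$ has a wall with
normal $\nu$.
\end{lemma}

\begin{proof}
The flat $G$ contains a parallel copy of $\Phi(V)$. Hence $G$ is the product
of $V$ and a line in $Y$, one of whose endpoints is $y_-$. The other one is
not $y_+$, for otherwise $G$ and $\im(\Phi)$ would be parallel at distance
$K>D$.
\end{proof}

\begin{lemma}[transport]\label{lem:transport}
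Charts that are matched in direction $e$ have the same walls parallel to $e$.
\end{lemma}

\begin{proof}
Let $\Phi,\Psi$ be the charts, and put $f:=f_\zeta$ for
$\zeta:=\Phi(\infty e)$. Consider a wall of $\Phi$ as in
Definition~\ref{def:wall}, with $e\in V$. The sides of the ideal triangle
$y_-y_+y_0$ give three flats $F_0=\im(\Phi)$, $F_1$, $F_2$ in $P(\Phi(V))$.
Since $e\in V$, the map $f$ is isometric on $P(\Phi(V))$. It is also isometric
on $Q:=P(\Psi(\R e))$, which contains $P(\Psi(V))$.

By Proposition~\ref{prop:parallel}, each $f(F_i)$ is parallel to $f(F_i')$ for
some flat $F_i'\subset Q$, and we may take $F_0'=\im(\Psi)$. Each $f(F'_i)$ is
a union of $(n-1)$-flats parallel to $f(\Psi(V))$, so
$F_i'\subset P(\Psi(V))$. In the cross section of $P(f(\Phi(V)))$, the six
image flats correspond to three pairs of parallel lines. These form two ideal
triangles with the same vertices, and hence with the same normalized Busemann
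functions.

Thus $F_0',F_1',F_2'$ determine a wall of $\Psi$. As the charts are matched,
$\beta_-$ takes the same value at $f(\Phi(p))$ and $f(\Psi(p))$ for every $p$.
So the two walls agree.
\end{proof}

The next argument is modeled on the holonomy around an ideal triangle
in~\cite{Lee}.

\begin{lemma}[reflection]\label{lem:reflect}
If $M,M'$ are non-parallel walls of $\Phi$, then the mirror image of $M'$ in
$M$ is a wall of $\Phi$.
\end{lemma}

\begin{proof}
Translate $\Phi$ so that $M=V$, that is, $\beta_-(\ell(t))=t$. Let $\ell_1$ be
a line from $y_-$ to $y_0$ and $\ell_2$ a line from $y_+$ to $y_0$, both
parametrized by $-\beta_0$. Put $\ell_3(t):=\ell(-t)$ and
$\Phi_i(v+t\nu):=(v,\ell_i(t))$. By the normalization,
\[
\beta_-(\ell(t))=\beta_-(\ell_1(t))=t,\qquad
\beta_+(\ell_2(t))=\beta_+(\ell_3(t))=t.
\]
By the flat strip theorem, applied in a limit,
$d(\ell(t),\ell_1(t+a))^2$ tends to a function of the form $(a-a_0)^2+s^2$ as
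$t\to-\infty$. Since $\beta_-$ is $1$-Lipschitz, this function is at least
$a^2$ for all $a$. Hence $a_0=0$.

It follows that $\Phi$ and $\Phi_1$ are matched in every direction $e$ with
$\la e,\nu\ra<0$. Likewise, $\Phi_1$ and $\Phi_2$ are matched if
$\la e,\nu\ra>0$, and $\Phi_2$ and $\Phi_3$ are matched if $\la e,\nu\ra<0$.
Both signs occur among the vectors parallel to $M'$. Applying
Lemma~\ref{lem:transport} three times, we see that $M'$ is a wall of $\Phi_3$.
This chart is the composition of $\Phi$ with the reflection in $M$.
\end{proof}

\begin{proposition}[angle bound]\label{prop:angles}
There is an integer $N$ such that any two non-parallel walls of a chart meet
at an angle of at least $\pi/N$.
\end{proposition}

\begin{proof}
We first bound the number of walls through the origin; compare the packing of
orthogonal half-spaces in~\cite{Sta1}. To such a wall $M$, with normal $\nu$,
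assign the point
\[
z_M:=\Phi_1((2C_0+3)\nu),
\]
in the notation of the preceding proof. By~(H2), $z_M$ lies in
$B(\Phi(0),3C_0+3)$ and has distance at least $C_0+3$ from $F:=\im(\Phi)$. If
$u\perp\nu$, then the ray from $z_M$ to $\Phi(\infty u)$ has constant distance
from $F$. If $\la u,\nu\ra<0$, then this ray eventually enters $N_{C_0}(F)$.

Given a second wall $M'$ through the origin, choose $u$ parallel to $M'$ with
$\la u,\nu\ra<0$. Comparing the rays from $z_M$ and $z_{M'}$ to
$\Phi(\infty u)$, we get $d(z_M,z_{M'})\ge3$. By bounded geometry, at most $N$
walls pass through any point, for a uniform $N$.

Two non-parallel walls have a common point. By Lemma~\ref{lem:reflect}, all
mirrors of the dihedral group they generate are walls through this point.
Hence their angle is a multiple of $\pi/k$ for some $k\le N$.
\end{proof}

\section{Thin regions}\label{sect:thin}

We return to the original space $X$. By Proposition~\ref{prop:flats} it
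contains a flat $F$, and we fix a chart $\Phi$ with image $F$. For a flat $G$
and $K>0$, consider the closed convex set
\[
\Omega_K(G):=\{p\in\R^n:d(\Phi(p),G)\le K\}.
\]
We will construct such sets that contain a ray but open up slowly along it.
Put $w:=D+D_2+2$.

\begin{lemma}[slow descent]\label{lem:slow}
Let $C,\kappa>0$, $K:=C+D_2$, and $t_0:=R(K)/\kappa$. Suppose that
$d(z,\Phi(p))\le C$, and that the ray $\rho$ from $z$ to $\eta\in\di F$
satisfies $d(\rho(t_0),F)\ge w-1$. Then there is a flat $G$ with
$\eta\in\di G$ such that $\Omega:=\Omega_K(G)$ contains $p+t\eta$ for all
$t\ge0$, and
\[
d(p+t\eta,\R^n\sm\Omega)\le\kappa t\quad\text{for all }t\ge t_0.
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:flats} (flats near rays), $\rho$ lies in
$N_{D_2}(G)$ for some flat $G$. Since $d(\rho(t),\Phi(p+t\eta))\le C$, the
first assertion holds.

Suppose that $\Omega$ contains $B(p+t_0\eta,R(K))$. By Lemma~\ref{lem:morse}
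(Morse Lemma), the point of $G$ nearest to $\rho(t_0)$ is then within distance
$D$ of $F$. Thus $d(\rho(t_0),F)\le w-2$, a contradiction. This proves the
inequality for $t=t_0$. It follows for $t\ge t_0$, because its left side is a
non-negative concave function on $[0,\infty)$.
\end{proof}

Branching at infinity yields thin regions that run outward. Put $K_1:=w+D_2$.

\begin{lemma}[outward regions]\label{lem:out}
Suppose that $\eta$ is generic and is not an interior point of $\bT F$ in
$\bT X$. Then for every $\kappa>0$ there is a flat $G$ such that, for all
sufficiently large $t$,
\[
0<d(t\eta,\R^n\sm\Omega_{K_1}(G))\le2\kappa t.
\]
\end{lemma}

\begin{proof}
Let $t_0:=R(K_1)/\kappa$. Choose $\xi\in\bT X\sm\bT F$ with
$\dT(\xi,\eta)\le1/t_0$. Along the ray from $\Phi(0)$ to $\xi$, the distance
from $F$ is non-decreasing and unbounded. Let $z$ be the point where it equals
$w$, and let $\Phi(p)$ be the point of $F$ nearest to $z$.

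The rays from $z$ to $\xi$ and to $\eta$ are at distance at most $1$ at time
$t_0$. Hence Lemma~\ref{lem:slow} applies with $C=w$ and gives the upper
bound. The lower bound follows from Lemma~\ref{lem:generic}, as $K_1>D$.
\end{proof}

From a boundary point of a thin region we can start a new one in any almost
tangential direction. Put $C_1:=K_1+R(K_1)$ and $K_2:=C_1+D_2$.

\begin{lemma}[tangential regions]\label{lem:tangent}
For every $\kappa>0$ there is an $L>0$ with the following property. Let $G$ be
a flat, $q\in\partial\Omega_{K_1}(G)$, and $\xi$ a unit vector such that both
points $q\pm L\xi$ are within distance $1$ of $\Omega_{K_1}(G)$. Then there is
a flat $G'$ such that $\Omega':=\Omega_{K_2}(G')$ contains $q+t\xi$ for all
$t\ge0$, and
\[
d(q+t\xi,\R^n\sm\Omega')\le\kappa t\quad\text{for all }t\ge L.
\]
\end{lemma}

\begin{proof}
Let $y$ be the point of $G$ nearest to $\Phi(q)$. Since
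$d(\Phi(q),G)=K_1>D$, Lemma~\ref{lem:morse} shows that there is a point
$z\in G\cap B(y,R(K_1))$ with $d(z,F)>K_1\ge w$. Note that
$d(z,\Phi(q))\le C_1$.

Let $\rho$ be the ray from $z$ to $\xi$, and put $t_0:=R(K_2)/\kappa$. We claim
that $d(\rho(t_0),F)\ge w-1$ if $L$ is sufficiently large. If not, we pass to
a limit of counterexamples with $L\to\infty$ and base points $\Phi(q)$. There
the line $\Phi(q+\R\xi)$ is within bounded distance of $G$. So $\rho$ is part
of a parallel line in $G$, and has constant distance at least $w$ from $F$.
This is a contradiction. Now choose also $L\ge t_0$, and apply
Lemma~\ref{lem:slow} with $C=C_1$.
\end{proof}

\section{Regular points}\label{sect:regular}

We need the following rolling theorem (Lemma~4 in~\cite{SchW}). If a convex
body in $\R^d$ contains the unit ball and $0\le\epsilon\le1$, then the
boundary points that lie in some $\epsilon$-ball contained in the body make up
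a proportion of at least $(1-\epsilon)^{d-1}$ of the surface area. We equip
the unit sphere of $\R^d$ with its uniform probability measure.

\begin{lemma}[smooth exits]\label{lem:roll}
For all $d\ge1$ and $\delta>0$ there is an $\epsilon>0$ such that the
following holds. Let $C\subsetneq\R^d$ be closed and convex, with
$W:=d(0,\R^d\sm C)>0$. Then for all unit vectors $u$ outside a set of measure
at most $\delta$, the line $\R u$ contains a point $b\in\partial C$ with
$|b|\le W/\epsilon$ that lies in a ball of radius $\epsilon W$ contained in
$C$.
\end{lemma}

\begin{proof}
This is clear for $d=1$. Let $d\ge2$, and assume that $W=1$. Then $C$ has a
supporting hyperplane at distance $1$ from the origin. Hence, for some
$\Lambda=\Lambda(d,\delta)>1$ and all $u$ outside a set of measure $\delta/2$,
the line $\R u$ meets $\partial C$ in the interior of $B(0,\Lambda)$.

Apply the rolling theorem to $C\cap B(0,\Lambda)$. The surface area of this
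body is at most that of $B(0,\Lambda)$, and the radial projection from its
boundary to the unit sphere is $1$-Lipschitz. For small $\epsilon$ this gives
the result.
\end{proof}

\begin{proposition}[regular point]\label{prop:regular}
The sphere $\bT F$ has an interior point in $\bT X$.
\end{proposition}

\begin{proof}
Suppose that it has none. Let $N$ be as in Proposition~\ref{prop:angles}, and
fix $m$ so large that among any $m$ hyperplanes in $\R^n$ there are two at an
angle less than $\pi/N$.

Put $d:=n-1$. We write $\R^n=\R^d\times\R$, identify $\R^d$ with
$\R^d\times\{0\}$, and call its translates \emph{horizontal}. For $a\in\R^d$,
put $v(a):=(a,1)$. The following observation will be used three times.
\begin{itemize}
\item[$(*)$] Let $|a|\le2$. If a convex set contains $x\pm Tv(a)$ and the
horizontal ball of radius $W$ about $x$, then it contains
$B(x,\min\{T,W\}/4)$.
\end{itemize}
Let $\delta=\delta(n)>0$ be a constant to be specified in Step~2, and let
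$\epsilon$ be given by Lemma~\ref{lem:roll}. Let $k$ be a large integer, and
let $T>0$.

We call a pair $(a,u)$, with $a,u\in\R^d$, $|a|\le2$, and $|u|=1$,
\emph{admissible} if there are a flat $G$, a number $W\in[k,12T/k]$, and a
point $b\in\R u$ with $|b|\le W/\epsilon$ and $d(\Phi(b),G)=K_2$, such that
$\Omega_{K_2}(G)$ contains
\begin{itemize}
\item the points $\pm Tv(a)$,
\item the horizontal ball of radius $W$ about $0$, and
\item a horizontal ball of radius $\epsilon W$ containing $b$.
\end{itemize}
Since $X$ is proper, the admissible pairs form a closed set. By $(*)$ and
Lemma~\ref{lem:morse}, $d(\Phi(0),G)\le D<K_2$ for large $k$. By convexity,
$b$ is therefore a boundary point of $\Omega_{K_2}(G)\cap\R^d$ in $\R^d$.

\smallskip
\emph{Step 1: finding admissible pairs.}
Let $L$ be given by Lemma~\ref{lem:tangent} for $\kappa=1/k$. Consider a point
$c\in\R^d$ with $|c|\le1$ such that $\eta:=v(c)/|v(c)|$ is generic. There is a
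$\sigma\in(0,1/k)$ such that, whenever $|a-c|\le4\sigma$,
\begin{enumerate}
\item[(i)] $|v(a)/|v(a)|-\eta|\le1/L$;
\item[(ii)] every set $\Omega_{K_2}(G')$ containing $\pm v(a)/\sigma$ contains
$B(0,k)$.
\end{enumerate}
Indeed, flats $G'$ violating (ii) for $\sigma\to0$ would subconverge to a flat
in $P_\eta\subset N_D(F)$. This flat is parallel to $F$ at distance less than
$D<K_2$, which is absurd.

By Lemma~\ref{lem:out} (outward regions) and $(*)$, there is a set
$\Omega=\Omega_{K_1}(G)$ such that for all sufficiently large $T$, the convex
set
\[
C(c):=\{a\in\R^d:Tv(a)\in\Omega\}
\]
satisfies $0<s(c):=d(c,\R^d\sm C(c))\le\sigma$. We claim that if $T$ exceeds
some $T(c)$, then
\begin{itemize}
\item[$(**)$] for every $a\in\partial C(c)\cap B(c,4s(c))$, the pair $(a,u)$
is admissible for all $u$ outside a set of measure at most $\delta$.
\end{itemize}

To see this, put $q:=Tv(a)\in\partial\Omega$ and $\xi:=-q/|q|$. As $\Omega$
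contains a ray in direction $\eta$, it contains $q+L\eta$. By~(i), this point
is within distance $1$ of $q-L\xi$. The set $\Omega$ also contains the segment
from $q$ to some point independent of $T$. For large $T$ this segment passes
within distance $1$ of $q+L\xi$.

Lemma~\ref{lem:tangent} (tangential regions) now gives a set
$\Omega'=\Omega_{K_2}(G')$ that contains $\pm Tv(a)$ and satisfies
$d(0,\R^n\sm\Omega')\le|q|/k\le3T/k$. By $(*)$ and~(ii), the number
$W:=d(0,\R^d\sm\Omega')$ lies in $[k,12T/k]$. Thus $(**)$ follows from
Lemma~\ref{lem:roll}, applied to $\Omega'\cap\R^d$.

\smallskip
\emph{Step 2: many admissible pairs on one line.}
In this step, $c_1,c_2,\dots$ denote positive constants depending only on $n$.
By Lemma~\ref{lem:generic}, Step~1 applies to almost every $c$ in the unit
ball. Fix $T$ so large that the points $c$ with $T(c)<T$ have outer measure at
least half that of the ball. By the Vitali covering lemma, there is a
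countable disjoint family of the corresponding balls $B(c,s(c))$ with
$\sum s(c)^d\ge c_1$.

Consider one of these balls, and write $s=s(c)$ and $C=C(c)$. The ball touches
$\partial C$ at a point $c+s\nu$, so $\la a-c,\nu\ra\le s$ for all $a\in C$.
If $x\in B(c,s/2)$ and $\la u,\nu\ra\ge1/2$, then the ray from $x$ in direction
$u$ leaves $C$ after time at most $3s$. Its exit point $a(x,u)$ lies in
$Z:=\partial C\cap B(c,4s)$. These pairs $(x,u)$ have measure $c_2s^d$.

For fixed $u$, the volume of the set of those $x$ for which $(a(x,u),u)$ is
not admissible is at most $s$ times the area of
\[
\{a\in Z:(a,u)\text{ is not admissible}\}.
\]
By convexity, $Z$ has area at most $c_3s^{d-1}$. (For $d=1$, area means
cardinality.) By $(**)$ and Fubini's theorem, the exceptional pairs $(x,u)$
have measure at most $\delta c_3s^d$. We choose $\delta:=c_2/(2c_3)$.

Let $E$ be the closed set of all $(x,u)$ with $|x|\le2$ for which there is an
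admissible pair $(a,u)$ with $a\in x+\R u$ and $|a-x|\le3/k$. Summing over the
balls, we see that $E$ has measure at least $c_1c_2/2$. By Fubini's theorem
there are a vector $u$ and a line parallel to $u$ on which the points $x$ with
$(x,u)\in E$ have length at least $c_4$. Among these we can pick $m$ points at
mutual distance at least $c_4/(2m)$. For large $k$ we thus obtain admissible
pairs $(a_1,u),\dots,(a_m,u)$ with
\begin{equation}\label{eq:separated}
a_i-a_j=\lambda_{ij}u,\qquad|\lambda_{ij}|\ge c_4/(4m)\quad(i\ne j).
\end{equation}

\smallskip
\emph{Step 3: crossings.}
Let $G_j,W_j,b_j$ be the data for $(a_j,u)$. Put $v_j:=v(a_j)$,
$\Omega_j:=\Omega_{K_2}(G_j)$, and $C_j:=\Omega_j\cap\R^d$. Let
$n_j\in\R^d$ be the outer unit normal at $b_j$ of the ball of radius
$\epsilon W_j$. Then $n_j$ is a supporting normal of $C_j$, so
$\la b_j,n_j\ra\ge W_j$ and $|\la u,n_j\ra|\ge\epsilon$.

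We now let $k\to\infty$. We can assume that $u$, $v_j$, and $n_j$ converge, and
we use the same letters for the limits. Let $H_j$ be the half-space
\[
H_j:=\{x\in\R^d:\la x,n_j\ra\le0\}+\R v_j .
\]
Its boundary contains $v_j$ but not $u$. By~\eqref{eq:separated}, the
hyperplanes $\partial H_1,\dots,\partial H_m$ are distinct. We show that for
any $i\ne j$, some chart in a member of $\cX$ has walls parallel to both
$\partial H_i$ and $\partial H_j$. In view of Proposition~\ref{prop:angles}
(angle bound), this contradicts the choice of $m$.

Since $\Omega_j$ is convex and contains $\pm Tv_j$, for $|t|<T$ we have
\begin{equation}\label{eq:slices}
(1-|t|/T)\,C_j\subset(\Omega_j-tv_j)\cap\R^d\subset(1+|t|/T)\,C_j.
\end{equation}
Hence the ray from $tv_j$ in the direction of $b_j$ leaves $\Omega_j$ at a
point $tv_j+g_j(t)u$, where
\[
|g_j(t)u-b_j|\le|t|\,|b_j|/T.
\]
The function $g_j$ is concave or convex, and so it is continuous. Moreover,
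$|g_j|\le24T/(\epsilon k)$. By~\eqref{eq:separated} and the intermediate value
theorem, the equation
\[
\lambda_{ij}t+g_i(t)-g_j(t)=0
\]
has a solution with $|t|/T\to0$. It gives a point
\[
p=tv_i+g_i(t)u=tv_j+g_j(t)u\in\partial\Omega_i\cap\partial\Omega_j
\]
with $|p|/T\to0$.

Let $x\in\R^d$ satisfy $\la x,n_j\ra<0$ for the limit normal. Fix $\theta>0$
sufficiently small. Then, for large $k$, the point $b_j+\theta W_jx$ lies
inside the given ball of radius $\epsilon W_j$, at a distance from its
boundary of at least a fixed multiple of $W_j$. Since $|t|/T\to0$ and
$|g_j(t)u-b_j|=o(W_j)$, it follows from~\eqref{eq:slices} that
$p+\theta W_jx\in\Omega_j$. As $W_j\to\infty$, convexity gives
$p+x\in\Omega_j$ for large $k$.

Furthermore, $\Omega_j-p$ contains the segments from $0$ to $\pm Tv_j-p$, and
these converge to the two halves of $\R v_j$. So every point of $H_j$ is a
limit of points of $\Omega_j-p$. The same holds for $i$ in place of $j$.

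Finally, pass to a limit of the pointed spaces $(X,\Phi(p))$, the charts
$\Phi(p+\cdot\,)$, and the flats $G_i,G_j$. For $l\in\{i,j\}$, the limit chart
maps $H_l$ into the $K_2$-neighborhood of the limit of $G_l$, and it maps the
origin to a point at distance exactly $K_2>D$ from this flat.
Lemma~\ref{lem:detect} (detecting walls) provides the two walls.
\end{proof}

\section{Rigidity}\label{sect:rigidity}

It remains to pass from one regular point to a building. The following
argument is that of Section~3 in~\cite{Sta1}, which builds on~\cite{BalsL}. We
include it because lines are so far only known to lie near flats.

\begin{lemma}[antipodes]\label{lem:antipodes}
Suppose that $X$ is as in Theorem~\ref{thm:main} and satisfies~{\rm(1)}. Then
every antipode of a regular point of $\bT X$ is regular.
\end{lemma}

\begin{proof}
Let $U$ be an open ball in $\bT X$, with center $\eta$ and radius $r<\pi/2$,
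that is contained in a round $(n-1)$-sphere. By invariance of domain, every
round $(n-1)$-sphere that meets $U$ contains $U$. We first show that if $\xi$
is an antipode of a point $u_0\in U$, then
\begin{equation}\label{eq:antipode}
\dT(\xi,u)=\pi-\dT(u_0,u)\quad\text{for all }u\in U.
\end{equation}
By (T2), there are lines from $u_0$ to points $\xi_k\to\xi$. By
Proposition~\ref{prop:flats}, $u_0$ and $\xi_k$ are opposite points of a round
$(n-1)$-sphere, so~\eqref{eq:antipode} holds for $\xi_k$. It follows for $\xi$
from the lower semicontinuity of $\dT$ and the triangle inequality.

Now let $\xi$ be an antipode of $\eta$. By~\eqref{eq:antipode}, every direction
at $\eta$ is tangent to a geodesic from $\eta$ to $\xi$. These geodesics form a
round $(n-1)$-sphere $S\supset U$, by the Lune Lemma (Lemma~2.5
in~\cite{BalB2} and Lemma~4.1 in~\cite{Lyt}).

Suppose that $0<s:=\dT(\xi',\xi)<r/3$. By (T1), the geodesic from $\xi'$ to
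$\xi$ extends in $S$ to a geodesic of length $\pi$. Its endpoint $u_0$ is an
antipode of $\xi'$ at distance $s$ from $\eta$. Let $\xi''$ be the point of
$S$ opposite to $u_0$. Then $s':=\dT(\xi',\xi'')\le2s$.

If $s'>0$, then extending the geodesic from $\xi'$ to $\xi''$ in the same way
yields an antipode of $\xi'$ at distance $s'$ from $u_0$. This point lies in
$U$, contrary to~\eqref{eq:antipode}. Hence $\xi'=\xi''\in S$, and $\xi$ is
regular.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (2) implies (1). In each non-trivial factor listed in~(3), every line
lies in a flat whose dimension is the asymptotic rank of the factor. The
asymptotic rank of a product is at most the sum of these ranks, by the
additivity of geometric dimension. Thus (3) implies (2).

Suppose that (1) holds. Points at Tits distance greater than $\pi$ are joined
by a line, and every line bounds a half-plane. Hence $\bT X$ is connected and
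has diameter $\pi$. By Proposition~\ref{prop:flats}, it is a union of round
$(n-1)$-spheres. So it has dimension $n-1$, and it is geodesically complete
by~(T1).

Let $A$ be the closed set of non-regular points. If $A$ is empty, then $\bT F$
is open and closed in $\bT X$. In this case $\bT X$ is a round sphere of
positive dimension, and hence a join. Otherwise, $A$ is a proper subset by
Proposition~\ref{prop:regular}, and it contains all antipodes of its points by
Lemma~\ref{lem:antipodes}. By (T3), $\bT X$ is a join or a spherical building.
A building of positive dimension that is not a join has a thick irreducible
structure (see Section~3 in~\cite{KleLe}). By (T4), $X$ is a symmetric space, a
Euclidean building, or a non-trivial product.

Finally, let $X=X_1\times X_2$ be such a product. Both factors are
geodesically complete and have bounded geometry. Given lines $c_1,c_2$ in the
factors, choose a half-flat containing their diagonal. Its projection
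$H_i\subset X_i$ is an affine image of a Euclidean half-space in a $\CAT(0)$
space. Thus $H_i$ is a flat or a flat half-space of some dimension $n_i$. It
contains $c_i$, and $n_1+n_2\ge n$. Since $X_1\times H_2\subset X$,
\[
n_1\le\asrk(X_1)\le n-n_2\le n_1,
\]
and similarly for $X_2$. Hence each factor satisfies~(1) with respect to its
own asymptotic rank $n_i<n$. If $n_i=1$, then the asymptotic cones of $X_i$
are $\R$-trees, and $X_i$ is Gromov hyperbolic. Now (3) follows by induction on
$n$.
\end{proof}

\end{document}
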